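\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\sm}{\mathrm{sm}}
\calclayout

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conv}[thm]{Convention}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Arithmetic purity for quartics]{Rational points and arithmetic purity for quartic hypersurfaces of dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
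Let $X$ be a smooth quartic hypersurface of dimension at least $4$ over a number field. We prove that one sufficiently general rational point, subject to explicit local conditions, generates a Zariski dense set of rational points. If $X$ is general, it then satisfies weak weak approximation, and arithmetic purity of strong approximation off a finite set of places. Over a totally imaginary field the local conditions disappear in dimension at least $5$, and on a general quartic of dimension at least $8$ any rational point suffices. The proof needs neither the circle method nor unirationality. It iterates the construction of asymptotic lines, which the Hasse--Minkowski theorem supplies at each step.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Arithmetic Purity in Small Dimension}
Let $k$ be a number field and $S$ a finite set of places. A smooth variety $U$ satisfies \emph{strong approximation off $S$} if $U(k)$ is dense in $U(\A_k^S)$, where $\A_k^S$ denotes the adeles without the components in $S$. A smooth proper variety with this property for some $S$ satisfies \emph{weak weak approximation}. Colliot-Th\'el\`ene's conjecture predicts weak weak approximation for every smooth projective rationally connected variety with a rational point. Wittenberg asked the following in \cite[Question 2.11]{Wit18}.

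\begin{quest}\label{question}
Suppose that a smooth variety $X$ satisfies strong approximation off $S$. Is the same true of $X\setminus Z$ for every closed subset $Z$ of codimension at least $2$?
\end{quest}

We say that $X$ satisfies \emph{arithmetic purity off $S$} if all the varieties $X\setminus Z$, including $X$ itself, satisfy strong approximation off $S$. The first examples were affine spaces and certain groups and homogeneous spaces \cite{CX18,Wei21,CLX19,CH20}. Zhang \cite{Zha26a} established arithmetic purity off $\emptyset$ for smooth complete intersections of very large dimension; for quartics his bound exceeds $49000$. He then derived purity from weak approximation for cubic hypersurfaces and for del Pezzo surfaces of degree $2$, $3$ and $4$ \cite{Zha26b}.

For quartics of small dimension the difficulty begins earlier, with the supply of rational points. The circle method gives the Hasse principle over $\Q$ from dimension $28$ \cite{MV19}, and weak approximation over number fields from dimension $47$ \cite{Ski97}. Below this range, the density results known to us either enlarge the ground field, as in the theorem of Harris and Tschinkel \cite{HT00}, or require a special equation or a rational linear subspace, as in \cite{Mas23}. The general quartic fourfold is not known to be unirational even over $\mathbb C$. We show that in every dimension at least $4$, one suitable rational point is enough.

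Let $X\subset\P^{n+1}_k$ be a smooth quartic of dimension $n\ge4$. In coordinates centered at a point $x\in X$, the tangent hyperplane section has an equation
\[
x_0^2\,a(u)+x_0\,b(u)+c(u)=0,
\]
where $a,b,c$ are forms of degrees $2,3,4$ in $n$ variables. Here $a=a_x$ is the second fundamental form. We call $x\in X(k)$ \emph{admissible} if at each place $v$ one of the following holds:
\begin{enumerate}
\item[(A1)] the system $a=b=0$ has a nonsingular solution over $k_v$;
\item[(A2)] $v$ is complex, or $v$ is finite and $\rk a\ge5$;
\item[(A3)] $v$ is real and $a$ has at least two positive and two negative eigenvalues.
\end{enumerate}
Let $X^{(5)}$ be the open set where $\rk a\ge5$ and $a,b,c$ is a regular sequence. It is dense if $n\ge5$. In Definition \ref{def circ} we describe, for all $n\ge4$, a dense open subset $X^\circ\supset X^{(5)}$.

\begin{thm}[Theorem \ref{density}]\label{intro density}
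Let $X$ be a smooth quartic hypersurface of dimension $n\ge4$ over a number field $k$. If $X^\circ(k)$ contains an admissible point, then $X(k)$ is Zariski dense. The same holds for the integral points of $X\setminus Z$, outside a suitable finite set of places, for every closed subset $Z$ of codimension at least $2$.
\end{thm}

Our main result concerns quartics that are \emph{polar-general} (Definition \ref{def general}). This geometric condition holds on a dense Zariski open subset $\mathcal G_n$, defined over $\Q$, of the space of all quartics of dimension $n$ (Proposition \ref{generic}).

\begin{thm}[Theorem \ref{main}]\label{intro main}
Let $X$ be a polar-general quartic of dimension $n\ge4$ over a number field $k$. If $X^\circ(k)$ contains an admissible point, then $X$ satisfies arithmetic purity off some finite set $S$. In particular, $X$ satisfies weak weak approximation.
\end{thm}

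The set $S$ does not depend on the subset $Z$ that is removed. Without real places the result takes a simple form.

\begin{cor}\label{intro cor}
Let $k$ be totally imaginary, let $n\ge5$, and let $X\in\mathcal G_n(k)$. The following are equivalent:
\begin{enumerate}
\item[(i)] $X^{(5)}(k)\ne\emptyset$;
\item[(ii)] $X(k)$ is Zariski dense;
\item[(iii)] $X$ satisfies weak weak approximation;
\item[(iv)] $X$ satisfies arithmetic purity off some finite set of places.
\end{enumerate}
If $n\ge8$, they are also equivalent to $X(k)\neq\emptyset$.
\end{cor}

For these quartics, Question \ref{question} thus has a positive answer after one enlargement of $S$. We do not show that this enlargement can be avoided. We also do not prove the Hasse principle, and the method does not reach threefolds.

\subsection{Proof Strategy}
A zero of $a_x$ is the direction of a line meeting $X$ at least three times at $x$. The fourth intersection point is rational if the direction is. The form $a_y$ at the new point $y$ has no evident zero, so the construction cannot simply be repeated over a function field. Over a number field it can be repeated point by point, provided that $a_y$ is isotropic at every place.

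For $n=4$ this is a condition at infinitely many places. It holds at a large prime unless the rank of $a_y$ drops to $2$ or less modulo that prime, and such a drop occurs in codimension at least $2$. We therefore impose the condition by means of arithmetic purity for the quadric $a_x=0$. Purity is thus needed even for the Zariski density of rational points.

The main geometric observation concerns the subvariety $D_x$ of points reached from $x$ in one step. It has codimension $2$, but it passes through $x$ and has the same Zariski tangent space there as $X$. Consequently no proper subvariety can trap the process. Applied to the reversed correspondence, the same observation shows that on a polar-general quartic the chains of $n+4$ steps from a given point reach every point of $X$, with split fibers. The Lang--Weil estimate then provides local chains at almost all places, and we approximate them one step at a time.

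\subsection{Tangent Constructions as an Arithmetic Method}
Asymptotic lines on quartics are classical. They were used on diagonal quartic surfaces by Richmond and by Logan, McKinnon and van Luijk \cite{Ric44,LMvL10}, and on special quartic threefolds by B.~Segre \cite{Seg60}. In those works the special equation provides the asymptotic directions. Highly tangent lines also underlie Cheng's unirationality bounds \cite{Che25}. The use of Hasse--Minkowski fiber by fiber in a family of quadrics is standard since \cite{CTSSD87}.

The closest precedents for Theorem \ref{intro main} are Swinnerton-Dyer's theorem on cubic surfaces \cite{SD01} and the theorem of Demeio, Streeter and Winter on del Pezzo surfaces of degree $2$ \cite{DSW24}, together with their extension to purity in \cite{Zha26b}. From them we take the plan of iterating a construction until its fibers are split. Their varieties are unirational over $k$, whereas our parameter spaces are towers of quadric bundles with no known sections. The proof of Lemma \ref{quadric} is a case of the connecting lemma of \cite{Zha26a}.

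\subsection{Applications to Diagonal Quartics and to Quintics}
The hypotheses of Theorem \ref{intro density} are easy to test. A diagonal quartic over $\Q$ in at least $7$ variables, with at least three coefficients of each sign, has Zariski dense rational points as soon as it has one with no zero coordinate (Corollary \ref{diagonal}). The density argument also applies to quintics of dimension at least $23$ over totally imaginary fields (Theorem \ref{quintic}). For comparison, the Hasse principle for smooth quintics over $\Q$ is known from dimension $99$ \cite{DW26}.

\subsection{The Organization of the Paper}
Section 2 studies one step of the construction, and Section 3 studies chains of steps. Section 4 contains the local arguments. The main theorems are proved in Section 5 and the applications in Section 6. Appendix A shows that a general quartic is polar-general.

\section{Asymptotic Lines}

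In this section, we introduce the asymptotic correspondence and bound the loci where it degenerates. Lemma \ref{no trap} is the source of all our density statements.

\begin{conv}
In Sections 2 and 3, $X=\{F=0\}\subset\P^{n+1}$ is a smooth quartic of dimension $n\ge4$ over a field $k$ of characteristic $0$. Points are geometric points unless a field is specified.
\end{conv}

Given $z\in X$, we can choose coordinates, said to be \emph{centered at $z$}, in which $z=(1:0:\dots:0)$ and
\begin{equation}\label{normal form}
F=x_0^3x_1+x_0^2A+x_0B+C,
\end{equation}
with $A,B,C$ forms of degrees $2,3,4$ in $x_1,\dots,x_{n+1}$. Their restrictions to $x_1=0$ are the forms $a,b,c$ in $u=(x_2,\dots,x_{n+1})$.

\begin{defn}
(i) In the space $\P(T_zX)=\P^{n-1}$ of tangent lines at $z$, put
\[
Q_z=\{a=0\},\qquad H_z=\{a=b=0\},\qquad L_z=\{a=b=c=0\}.
\]
These schemes parametrize the lines with contact at least $3$ at $z$, the lines with contact at least $4$, and the lines contained in $X$. They do not depend on the coordinates.

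(ii) Let $X^\flat\subset X$ be the open set of points $z$ with $\rk a_z\ge3$ and $\dim L_z=n-4$. Put $Z_0=X\setminus X^\flat$. Note that $X^{(5)}\subset X^\flat$.

(iii) Let $W$ be the variety of pairs $(z,\ell)$ with $z\in X^\flat$ and $\ell\in Q_z^{\sm}\setminus L_z$. The projection $\pi:W\to X^\flat$ is smooth, and we write $W_z$ for its fibers. The \emph{residual map} $\rho:W\to X$ is defined by $\ell\cdot X=3z+\rho(z,\ell)$. In centered coordinates,
\begin{equation}\label{residual}
\rho(z,u)=(-c(u):0:b(u)u).
\end{equation}
\end{defn}

Write $F(sx+ty)=\sum_i s^{4-i}t^iF_i(x,y)$, so that $F_i(x,y)=F_{4-i}(y,x)$. Put
\[
\Gamma=\{(x,y)\in X\times X\mid F_1(x,y)=F_2(x,y)=0\},
\]
with projections $p(x,y)=x$ and $q(x,y)=y$. We regard $D_x=p^{-1}(x)$ and $P_y=q^{-1}(y)$ as subschemes of $X$. From \eqref{normal form} we get
\[
F_1(z,x)=x_1,\qquad F_2(z,x)=3x_0x_1+A,\qquad F_3(z,x)=3x_0^2x_1+2x_0A+B,
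\]
and therefore
\begin{align}
D_z&=\{x_1=a=x_0b+c=0\},\label{D}\\
P_z&=\{A+3x_0x_1=B-3x_0^2x_1=C+x_0^3x_1=0\}.\label{P}
\end{align}
Both schemes contain $z$. The linear part at $z$ of each equation is a multiple of $x_1$, so
\begin{equation}\label{tangent}
T_zD_z=T_zP_z=T_zX.
\end{equation}

\begin{lem}\label{one step}
Let $z\in X^\flat$.

(i) The variety $W_z$ is integral, and its complement in $Q_z$ has codimension at least $2$.

(ii) The set $W_z\cap H_z$ is nonempty and $\rho$ maps it to $z$.

(iii) The scheme $D_z$ is integral of dimension $n-2$, and $\rho:W_z\setminus H_z\to D_z$ is an open immersion.
\end{lem}

\begin{proof}
The quadric $Q_z$ is integral of dimension $n-2$. Its vertex and $L_z$ have dimension at most $n-4$, while $H_z$ has dimension $n-3$. With \eqref{residual}, this gives (i) and (ii).

By \eqref{D}, the part of $D_z$ where $b\ne0$ is isomorphic to $Q_z\setminus H_z$ through the formula \eqref{residual}. The part where $b=0$ is the cone over $L_z$, of dimension $n-3$. Hence $D_z$ is an irreducible and generically reduced complete intersection of dimension $n-2$, so it is integral.
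\end{proof}

By (i) and (ii), if $U\subset X$ is an open set containing $z\in X^\flat$, then
\begin{equation}\label{return}
W_z\cap\rho^{-1}(U)\ \text{ is open and dense in }W_z.
\end{equation}

\begin{lem}\label{no trap}
Let $E$ be a nonempty set of points of $X^\flat$, with Zariski closure $\overline E$. If $D_z\subset\overline E$ for every $z\in E$, then $\overline E=X$.
\end{lem}

\begin{proof}
Give $\overline E$ its reduced structure, and choose $z\in E$ at which it is smooth. Since $D_z$ is reduced, it is a subscheme of $\overline E$. By \eqref{tangent}, $\dim_z\overline E=\dim T_z\overline E=n$.
\end{proof}

\begin{lem}\label{codim}
(i) The locus where $\rk a_z\le j$ has dimension at most $j$.

(ii) The subset $Z_0$ has codimension at least $2$ in $X$.
\end{lem}

\begin{proof}
(i) The Gauss map of $X$ is finite, since it is given by cubic forms without common zeros. Its differential at $z$ has rank $\rk a_z$. In characteristic $0$, its restriction to any subvariety is generically an immersion. This proves (i).

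(ii) By (i), the locus where $\rk a_z\le2$ has dimension at most $2\le n-2$. It remains to exclude an irreducible closed subset $Y$ with $\dim Y\ge n-1$ and $\dim L_z\ge n-3$ for all $z\in Y$. Given such a $Y$, choose an irreducible closed family of pointed lines $(z,\ell)$ in $X$ that maps onto $Y$, with all components of all fibers of dimension at least $n-3$.

If these lines cover $X$, a general one is free \cite[II.3.11]{Kol96}. Then $L_z$ has dimension $\deg N_{\ell/X}=n-4$ at $\ell$, a contradiction. So $Y$ is a divisor and contains all the lines of the family.

Let $z\in Y$ be general. Then $\rk a_z\ge n-1\ge3$ by (i), so $a_z$ does not vanish on the hyperplane $T_zY$. The lines of the family through $z$ therefore fill a component of a quadric in $\P(T_zY)=\P^{n-2}$. Thus $z$ lies on a linear space or an integral quadric $\Lambda\subset X$ of dimension $n-2$. We obtain a contradiction by showing that there are only finitely many such $\Lambda$.

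Write $\Lambda=\{g_1=g_2=g_3=0\}$, with degrees $(1,1,1)$ or $(1,1,2)$, and $F=\sum g_ih_i$. As $X$ is smooth, the $h_i$ have no common zero on $\Lambda$. Hence $n=4$, and $h_1,h_2,h_3$ is a regular sequence in the homogeneous coordinate ring of $\Lambda$. A first order deformation of $\Lambda$ in $X$ is a relation $\sum g_i'h_i=0$ of degree $4$ in this ring. All relations are generated by the Koszul relations, which have degree at least $5$. So $\Lambda$ is an isolated point of its Hilbert scheme, and finiteness follows.
\end{proof}

\begin{lem}\label{avoid}
Let $Z\supset Z_0$ be a closed subset of codimension at least $2$. Then
\[
X_Z=\{x\in X\setminus Z\mid \dim(D_x\cap Z)\le n-4\}
\]
is open and dense in $X$.
\end{lem}

\begin{proof}
Openness follows from the properness of $p$. In coordinates centered at $y$, the scheme $P_y$ is cut out on $X$ by $G_2=A+3x_0x_1$ and $G_3=B-3x_0^2x_1$. In particular $\dim P_y\le n-1$.

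Suppose that equality holds. By the Lefschetz theorem, a divisorial component of $P_y$ has homogeneous ideal $(F,G)$ for some form $G$. For degree reasons $G$ divides $G_2$ and $G_3$. If $a_y\ne0$, then $G_2$ is irreducible, so $G_3=G_2(M-x_0)$ with $M$ linear in $x_1,\dots,x_{n+1}$. Comparing coefficients of $x_0$ gives $A=3x_1M$, which contradicts $a_y\neq 0$. Hence $a_y=0$, and by Lemma \ref{codim}(i) there are only finitely many such $y$.

It follows that $\dim q^{-1}(Z)\le\max(2n-4,n-1)=2n-4$. The general fiber of $p:q^{-1}(Z)\to X$ therefore has dimension at most $n-4$.
\end{proof}

\begin{defn}\label{def circ}
We put $X^\circ=X^{(5)}\cup X_{Z_0}$. It is open and dense by Lemmas \ref{codim} and \ref{avoid}.
\end{defn}

\section{Chains of Asymptotic Lines}

In this section, we show that on a polar-general quartic the space of chains of length $n+4$ between two given points is split. We stress that the endpoint is arbitrary.

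\begin{defn}\label{def general}
A smooth quartic $X$ is \emph{polar-general} if, for every geometric point $y$, the scheme $P_y$ is integral of dimension $n-2$ and meets $X^\flat$.
\end{defn}

The map $(\pi,\rho)$ identifies the open subset $\{\rho\ne\pi\}$ of $W$ with an open subscheme of $\Gamma$. This subscheme consists of the pairs $(x,y)$ such that $x\in X^\flat$, $F_3(x,y)\ne0$, and the line $\overline{xy}$ is a smooth point of $Q_x$. Let $W'$ be the part of it where $q$ is smooth.

\begin{lem}\label{reverse}
Let $X$ be polar-general. Then $q$ is flat, and $W'$ meets each $P_y$ in a dense open subset. In particular $\rho:W'\to X$ is smooth and surjective, with geometrically integral fibers.
\end{lem}

\begin{proof}
The scheme $\Gamma$ is cut out by two equations in $X\times X$, and all fibers of $q$ have dimension $n-2$. So $q$ is flat, and it is smooth at the smooth points of its fibers.

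Let $x$ be a general point of $P_y$. Then $P_y$ is smooth at $x$, and $x\in X^\flat$. By \eqref{P} the homogeneous ideal of the integral complete intersection $P_y$ contains no linear form, so $F_3(x,y)=F_1(y,x)\ne0$. Finally, take coordinates centered at $x$ and write $y=(y_0:0:u)$. The differential of $F_1(\,\cdot\,,y)$ at $x$, restricted to $T_xX$, is the linear form $\partial_ua$. It is nonzero because $P_y$ is smooth of codimension $2$ at $x$. So $u$ is a smooth point of $Q_x$.
\end{proof}

\begin{defn}
For $m\ge1$, the \emph{space of chains} is
\[
W_m=\{(w_1,\dots,w_m)\in W^m\mid \rho(w_j)=\pi(w_{j+1})\text{ for }1\le j<m\}.
\]
Put $e_0=\pi(w_1)$ and $e_j=\rho(w_j)$ for $1\le j\le m$. Let $W_m(x)$ be the fiber of $e_0$ over $x\in X^\flat$.
\end{defn}

The morphism $e_0:W_m\to X^\flat$ is smooth. By Lemma \ref{one step}(ii), $W_m(x)$ contains chains with $e_0=\dots=e_m=x$. The map $W_{m+1}(x)\to W_m(x)$ is smooth, and its nonempty fibers are geometrically integral. By induction, $W_m(x)$ is geometrically integral.

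\begin{prop}\label{chains}
Let $X$ be polar-general, let $K/k$ be a field extension, and let $x\in X^\flat(K)$. Put $m=n+4$. Then $W_m(x)$ has an open subscheme on which $e_m$ is smooth and surjective onto $X_K$, with geometrically integral fibers.
\end{prop}

\begin{proof}
In Steps 1 and 2 we may assume that $K$ is algebraically closed.

\medskip\noindent
\textit{Step 1: The map $e_3:W_3(x)\to X$ is dominant.}

Let $Y_j$ be the closure of the image of $e_j:W_j(x)\to X$. It is irreducible and contains $x$, so the points $z\in X^\flat$ in the image of $e_j$ are dense in $Y_j$. For such $z$ we have $z\in D_z\subset Y_{j+1}$. Hence $Y_j\subset Y_{j+1}$, and by Lemma \ref{no trap} equality forces $Y_j=X$. Since $Y_1=D_x$ has codimension $2$, we get $Y_3=X$.

\medskip\noindent
\textit{Step 2: The generic fiber of $e_4$ is geometrically integral.}

For $j=3,4$, let $E_j$ be the algebraic closure of $K(X)$ in $K(W_j(x))$, where $K(X)$ is embedded through $e_j$. We must show that $E_4=K(X)$. Both $\pi$ and $\rho$ have geometrically integral generic fiber, so
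\[
E_3'=E_3\otimes_{K(X),\pi}K(W)\quad\text{and}\quad E_4'=E_4\otimes_{K(X),\rho}K(W)
\]
are fields. Since $W_4(x)=W_3(x)\times_{X,\pi}W$, the field $E_3'$ is the algebraic closure of $K(W)$ in $K(W_4(x))$. Therefore $K(W)\subset E_4'\subset E_3'$.

Let $\Delta\subset X$ be a prime divisor. By Lemma \ref{reverse}, $q^{-1}(\Delta)$ is irreducible, and $R=W'\cap q^{-1}(\Delta)$ is dense in it. Every $D_z$ meets $\Delta$, being cut out on $X$ by two hypersurfaces. So the prime divisor $R\subset W'$ dominates $X$ under $\pi$. Its valuation is then trivial on $\pi^*K(X)$, and $E_3'/K(W)$ is unramified along $R$. The same follows for $E_4'/K(W)$. As $\rho$ is smooth on $W'$, and normalization commutes with smooth base change, $E_4/K(X)$ is unramified along $\Delta$.

By purity of the branch locus, the normalization of $X$ in $E_4$ is \'etale over $X$. Since $X$ is simply connected, $E_4=K(X)$.

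\medskip\noindent
\textit{Step 3: Reaching every point.}

By Step 2 and generic smoothness, there is a dense open subset $V_4\subset X_K$ such that $W_4^*=e_4^{-1}(V_4)\to V_4$ is smooth with geometrically integral fibers. For $j\ge4$ define
\[
W^*_{j+1}=W^*_j\times_{X,\pi}W'\subset W_{j+1}(x),\qquad V_{j+1}=e_{j+1}(W_{j+1}^*).
\]
Assume that $W_j^*\to V_j$ is smooth with geometrically integral fibers. Then $W^*_{j+1}\to W'\to X$ is smooth. Its fiber over $y$ is the inverse image in $W_j^*$ of a dense open subset of $P_y$. This fiber is geometrically integral if $P_y$ meets $V_j$, and empty otherwise.

Let $B_j=X_K\setminus V_j$, with its reduced structure. If $y\in B_{j+1}$, then the reduced scheme $P_y$ is contained in $B_j$. By \eqref{tangent}, $y\in B_j$ and $\dim T_yB_j=n$. So $B_{j+1}$ lies in the singular locus of $B_j$. As $\dim B_4\le n-1$, we conclude that $B_{n+4}=\emptyset$.
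\end{proof}

\section{Local Chains}

In this section, we find open sets of local points in which the construction can be continued indefinitely. We then connect local points at almost all places.

\begin{conv}
In Sections 4 and 5, $X$ is a smooth quartic of dimension $n\ge4$ over a number field $k$. Calligraphic letters denote integral models outside a finite set of places.
\end{conv}

We repeatedly use that a nonempty $v$-adic open subset of a smooth integral variety is Zariski dense. We also need the following standard consequence of the Lang--Weil estimate and Hensel's lemma; see \cite[Lemma 2.10]{DSW24} and \cite[Proposition 3.3]{Zha26b}. A scheme over a field is \emph{split} if it has a nonempty geometrically integral open subscheme.

\begin{lem}\label{LW}
Let $Y\to Y'$ be a smooth morphism of $k$-varieties whose fiber over every scheme point of $Y'$ is split. Then $\mathcal Y(\O_v)\to\mathcal Y'(\O_v)$ is surjective for almost all $v$.
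\end{lem}

\begin{defn}
A subset $N\subset X^\flat(k_v)$ is \emph{stable} if it is open and, for every $x\in N$, there is $w\in W_x(k_v)$ with $\rho(w)\in N$. Let $\Omega_v$ be the union of all stable subsets. It is itself stable.
\end{defn}

\begin{lem}\label{stable}
Let $U\subset X^\flat$ be a Zariski open subset.

(i) The set $\Omega_v\cap U(k_v)$ is stable for every $v$.

(ii) The set $\U(\O_v)$ is stable for almost all $v$.

(iii) A point of $X^\flat(k_v)$ satisfying (A1), (A2) or (A3) lies in $\Omega_v$.
\end{lem}

\begin{proof}
(i) Let $x\in\Omega_v\cap U(k_v)$. The points $w\in W_x(k_v)$ with $\rho(w)\in\Omega_v$ form a nonempty open set. By \eqref{return}, it meets $\rho^{-1}(U)$.

(ii) By \eqref{return}, Lemma \ref{LW} applies to $\pi:\pi^{-1}(U)\cap\rho^{-1}(U)\to U$.

(iii) Each of the three conditions defines an open subset of $X^\flat(k_v)$; for (A1) this is the implicit function theorem. We check that each of these subsets is stable.

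Under (A1), the smooth $k_v$-points of $H_x$ are not all contained in $L_x$, which has smaller dimension. So there is a $k_v$-point $w$ of $W_x\cap H_x$, and $\rho(w)=x$.

Under (A2) with $v$ complex, use Lemma \ref{one step}(ii). If $v$ is finite, then $Q_x$ has a smooth $k_v$-point, because nondegenerate forms in five variables are isotropic. By \eqref{return}, some $w\in W_x(k_v)$ has $\rho(w)\in X^{(5)}$.

Under (A3), $Q_x^{\sm}$ contains a real line. The identity component of the automorphism group of $a$ acts transitively on $Q_x^{\sm}$, and its real points are Zariski dense. By Kleiman's theorem \cite{Kle74} and Lemma \ref{one step}(i), a general real translate of the line lies in $W_x$. The cubic form $b$ has a real zero $w$ on this line, and $\rho(w)=x$.
\end{proof}

\begin{prop}\label{local chains}
Let $X$ be polar-general and $m=n+4$. For almost all $v$, every pair $(x,y)\in\X^\flat(\O_v)\times X(k_v)$ is the image under $(e_0,e_m)$ of a point of $W_m(k_v)$.
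\end{prop}

\begin{proof}
Let $Y\subset W_m$ be the locus where $(e_0,e_m):W_m\to X^\flat\times X$ is smooth. Source and target are smooth over $X^\flat$, so $Y$ meets each $W_m(x)$ in the smooth locus of $e_m|_{W_m(x)}$. Take a scheme point of $X^\flat\times X$ and apply Proposition \ref{chains} over its residue field. We find that the fiber of $Y$ over this point is split. Now Lemma \ref{LW} applies, and $X(k_v)=\X(\O_v)$ because $X$ is proper.
\end{proof}

\section{Arithmetic Purity}

In this section, we prove the main theorems. The only global inputs are the Hasse principle and weak approximation for quadrics.

\begin{lem}\label{quadric}
Let $Q\subset\P^{n-1}_k$ be a quadric of rank at least $3$. Let $V\subset Q^{\sm}$ be an open subset whose complement in $Q$ has codimension at least $2$. Then $V(k)$ is dense in $V(\A_k)$.
\end{lem}

\begin{proof}
Let $\prod_vN_v\subset V(\A_k)$ be a nonempty open set, with $N_v=\mathcal V(\O_v)$ outside a finite set $T$. By Hasse--Minkowski, $Q$ has a smooth rational point, so $V$ is rational and satisfies weak approximation. Choose $u\in V(k)$ lying in $N_v$ for $v\in T$. The set $T'$ of places with $u\notin N_v$ is finite. Choose $u'\in V(k)$, not orthogonal to $u$, lying in $N_v$ for $v\in T'$.

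The line $\overline{uu'}$ meets $Q$ only in $u$ and $u'$. The planes containing it form a $\P^{n-3}$, and $\dim(Q\setminus V)\le n-4$. So a general such plane over $k$ cuts $Q$ in a smooth conic $C\subset V$, and $C\cong\P^1_k$. For every $v$, the open set $C(k_v)\cap N_v$ contains $u$ or $u'$. For almost all $v$ it is the whole of $C(k_v)$, since $C$ is proper. Weak approximation on $C$ gives a rational point in $\prod_vN_v$.
\end{proof}

In the next two lemmas, $Z\supset Z_0$ is a closed subset of codimension at least $2$, and $U=X\setminus Z$. A \emph{box} is a product $N=\prod_vN_v$ of open sets $N_v\subset U(k_v)$, with $N_v=\U(\O_v)$ for almost all $v$.

\begin{lem}\label{step}
Let $x\in X_Z(k)$ and let $N$ be a box. Suppose that $\rho(W_x(k_v))$ meets $N_v$ for every $v$. Then the points of $X_Z(k)\cap N$ lying on $D_x$ are Zariski dense in $D_x$.
\end{lem}

\begin{proof}
Put $V=W_x\cap\rho^{-1}(U)$. The divisor $W_x\cap H_x$ is mapped to $x\in U$. Away from it, $\rho$ is an open immersion into $D_x$, and $\dim(D_x\cap Z)\le n-4$. With Lemma \ref{one step}(i), this shows that $Q_x\setminus V$ has codimension at least $2$ in $Q_x$.

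The inverse image of $N$ under $\rho:V(\A_k)\to U(\A_k)$ is open. It is nonempty by the hypothesis, since for almost all $v$ the variety $V$ has integral points and these map to $\U(\O_v)$. By Lemma \ref{quadric} it contains rational points. They are Zariski dense in $V$, because we may shrink the open set at one place to avoid any proper closed subset. By \eqref{return}, those that map into $X_Z$ are still Zariski dense.
\end{proof}

\begin{lem}\label{dichotomy}
Let $N$ be a box all of whose factors are stable. Then $X_Z(k)\cap N$ is empty or Zariski dense in $X$.
\end{lem}

\begin{proof}
Lemma \ref{step} applies to every point of this set, and we conclude by Lemma \ref{no trap}.
\end{proof}

\begin{thm}\label{density}
Suppose that $X^\circ(k)$ contains an admissible point. Let $Z\supset Z_0$ be a closed subset of codimension at least $2$, and put $U=X\setminus Z$. Then for every sufficiently large finite set $S$ of places, the set
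\[
E(Z,S)=X_Z(k)\cap\Big(\prod_{v\in S}\big(\Omega_v\cap U(k_v)\big)\times\prod_{v\notin S}\U(\O_v)\Big)
\]
is Zariski dense in $X$.
\end{thm}

\begin{proof}
Let $E$ be the set of points of $X^\flat(k)$ that lie in $\Omega_v$ for every $v$. If $E$ meets $X_Z$, then the conclusion holds for $Z$. Indeed, for large $S$ the set $E(Z,S)$ is then nonempty, and Lemmas \ref{stable} and \ref{dichotomy} apply. By Lemma \ref{avoid}, it is therefore enough to prove that $E$ is Zariski dense.

By Lemma \ref{stable}(iii), $E$ meets $X_{Z_0}$ or $X^{(5)}$. In the first case $E$ contains the dense set $E(Z_0,S)$ for large $S$.

In the second case, let $x$ be any point of $E\cap X^{(5)}$. The quadric $Q_x$ has smooth points everywhere locally, so $W_x$ is rational. By weak approximation and \eqref{return}, there is a Zariski dense set of $w\in W_x(k)$ such that $\rho(w)\in X^{(5)}$ and $\rho(w)\in\Omega_v$ for all real $v$. At the other places $\rho(w)$ satisfies (A2), so $\rho(w)\in E\cap X^{(5)}$. Lemma \ref{no trap} now shows that $E\cap X^{(5)}$ is Zariski dense.
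\end{proof}

Theorem \ref{intro density} follows on replacing $Z$ by $Z\cup Z_0$. We come to the main theorem.

\begin{thm}\label{main}
Let $X$ be polar-general, and suppose that $X^\circ(k)$ contains an admissible point. Then there is a finite set $S$ of places such that $X\setminus Z$ satisfies strong approximation off $S$ for every closed subset $Z$ of codimension at least $2$.
\end{thm}

\begin{proof}
Put $m=n+4$.

\medskip\noindent
\textit{Step 1: The set $S$ and the starting point.}

Choose $S$, containing the archimedean places, so that $E(Z_0,S)$ is Zariski dense and the conclusion of Proposition \ref{local chains} holds for all $v\notin S$. This choice does not involve $Z$.

Now let $Z$ be given and put $U=X\setminus Z$. For any dense open $U'\subset U$, the image of $U'(\A_k^S)$ is dense in $U(\A_k^S)$. We may therefore assume that $Z\supset Z_0$. By Lemma \ref{avoid} we can choose
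\[
y_0\in E(Z_0,S)\cap X_Z.
\]
Let $\prod_{v\notin S}N_v$ be a nonempty basic open subset of $U(\A_k^S)$. Choose a finite set $T\supset S$ such that for $v\notin T$ the set $N_v$ equals $\U(\O_v)$, is stable, and contains $y_0$.

\medskip\noindent
\textit{Step 2: A sequence of boxes.}

We define boxes $N^0,\dots,N^m$. For $v\in S$ put $N_v^j=\Omega_v\cap U(k_v)$, and for $v\notin T$ put $N_v^j=\U(\O_v)$. For $v\in T\setminus S$ put
\[
N^m_v=N_v,\qquad N_v^{j-1}=\{x\in U(k_v)\mid \rho(W_x(k_v))\cap N_v^j\ne\emptyset\}.
\]
These sets are open because $\pi$ is smooth. At every place $v$, by stability or by definition,
\begin{equation}\label{forward}
x\in N_v^{j-1}\ \Longrightarrow\ \rho(W_x(k_v))\cap N_v^j\ne\emptyset\qquad(1\le j\le m).
\end{equation}

We claim that $y_0\in N^0$. Only the places $v\in T\setminus S$ need an argument. There $y_0\in\X^\flat(\O_v)$, so by Proposition \ref{local chains} the chains in $W_m(y_0)(k_v)$ ending in $N_v$ form a nonempty open set. The variety $W_m(y_0)$ is smooth and geometrically integral. The chains with $e_1,\dots,e_m\in U$ form a Zariski open subset of it, which is nonempty because it contains the chains that stay at $y_0$. So some $k_v$-chain from $y_0$ stays in $U$ and ends in $N_v$. This proves the claim.

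\medskip\noindent
\textit{Step 3: A global chain.}

Suppose that $y_{j-1}\in X_Z(k)\cap N^{j-1}$ has been constructed. By \eqref{forward} and Lemma \ref{step}, there is a point $y_j\in X_Z(k)\cap N^j$. After $m$ steps we obtain $y_m\in U(k)$ lying in $N_v$ for all $v\notin S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro cor}]
Every point of $X^{(5)}(k)$ satisfies (A2) at all places, so (i) implies (iv) by Theorem \ref{main}. The implications (iv)$\Rightarrow$(iii)$\Rightarrow$(ii) are clear. By Lemma \ref{codim}, $X^{(5)}$ is dense for $n\ge5$, so (ii) implies (i). For $n\ge8$ we have $X^{(5)}=X$ by Proposition \ref{generic}.
\end{proof}

\section{Application: Diagonal Quartics and Quintics}

In this section, we verify the hypotheses of Theorem \ref{intro density} for diagonal equations. We then carry the density argument over to degree $5$.

\begin{cor}\label{diagonal}
Let $X$ be given by $\sum_{i=1}^s\lambda_ix_i^4=0$ over a number field $k$, with $s\ge7$ and all $\lambda_i\ne0$. Suppose that at each real place at least three of the $\lambda_i$ are positive and at least three are negative. If $X$ has a rational point with no zero coordinate, then $X(k)$ is Zariski dense.
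\end{cor}

\begin{proof}
After scaling the coordinates, which preserves the signs, the point is $x=(1:\dots:1)$. This vector is isotropic for $\sum\lambda_iu_i^2$, and $a_x$ is proportional to the induced form on $x^\perp/x$. So $a_x$ has rank $n=s-2\ge5$, and (A3) holds at the real places.

The affine cone over the union of the lines through $x$ is
\[
M=\Big\{u\in\mathbb A^s\ \Big|\ \sum_i\lambda_iu_i^j=0\text{ for }1\le j\le4\Big\}.
\]
Where the coordinates of $u$ take at least four values, the Jacobian matrix has rank $4$ by Vandermonde's formula. The remaining points form a set of dimension at most $3\le s-4$. Hence $\dim M=s-4$ and $\dim L_x=n-4$. Thus $x$ is an admissible point of $X^{(5)}$.
\end{proof}

On a quintic of dimension $n$, the tangent hyperplane section at a point has an equation $x_0^3a+x_0^2b+x_0c+d=0$. Here $a,b,c,d$ are forms of degrees $2,3,4,5$ in $n$ variables.

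\begin{thm}\label{quintic}
Let $X$ be a smooth quintic hypersurface of dimension $n\ge23$ over a totally imaginary number field $k$. Suppose that at some rational point the form $a$ is nondegenerate, the sequence $a,b,c,d$ is regular, and $\{a=b=0\}\subset\P^{n-1}$ is smooth. Then $X(k)$ is Zariski dense.
\end{thm}

\begin{proof}
The three conditions define an open subset $X'\subset X$. Let $x\in X'(k)$, and put $Q=\{a=0\}$ and $H=\{a=b=0\}$. We first show that $H(k)$ is Zariski dense in $H$.

Anisotropic quadratic forms over $k$ have at most four variables, so $Q$ contains a $k$-linear space $\Lambda\cong\P^9$. Let $Y\subsetneq H$ be closed. The group $\mathrm{SO}(a)$ acts transitively on $Q$ and has Zariski dense rational points. By Kleiman's theorem, for general $g\in\mathrm{SO}(a)(k)$ the scheme $g\Lambda\cap H$ is a smooth cubic in $g\Lambda$ that is not contained in $Y$. A smooth cubic hypersurface in $\P^9$ over a number field has a rational point \cite{BV14}, and is therefore unirational \cite{Kol02}. So $H(k)\not\subset Y$.

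The residual points of the lines parametrized by $H$ are dense in the subscheme
\[
D_x=\{a=b=x_0c+d=0\}
\]
of the tangent hyperplane. As in Lemma \ref{one step}, $D_x$ is an integral complete intersection birational to $H$. It contains $x$, and $T_xD_x=T_xX$. Hence $D_x$ lies in the closure of $X'(k)$ for every $x\in X'(k)$. The proof of Lemma \ref{no trap} now shows that this closure is $X$.
\end{proof}

\appendix

\section{General Quartics}

In this appendix, we verify Definition \ref{def general} for a general quartic by counting conditions.

\begin{prop}\label{generic}
For $n\ge4$, the space of quartics of dimension $n$ has a dense open subset $\mathcal G_n$, defined over $\Q$, whose members are smooth and polar-general. For $n\ge8$ it can be chosen so that its members also satisfy $X^{(5)}=X$.
\end{prop}

\begin{proof}
The conditions are constructible and defined over $\Q$, so it suffices to check them for a general complex quartic. Let $\mathcal A$ be the affine space of triples $(A,B,C)$ in \eqref{normal form}. Suppose that a constructible, projectively invariant property of pointed quartics fails in codimension at least $j$ in $\mathcal A$. Then on a general quartic it fails in codimension at least $j$. In particular it holds at every point if $j>n$.

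\medskip\noindent
\textit{Step 1: The forms $a,b,c$.}

Vanishing on a given projective variety of dimension $j$ imposes at least $\binom{j+e}{e}$ conditions on forms of degree $e$, as a finite linear projection to $\P^j$ shows. Choosing $a$, $b$, $c$ in turn, we see that they fail to be a regular sequence in codimension at least
\[
\min\Big\{\tbinom{n+1}2,\tbinom{n+1}3,\tbinom{n+1}4\Big\}>n.
\]
So for general $X$ we have $\dim L_y=n-4$ at every point $y$. By \eqref{P}, $P_y\cap\{x_1=0\}$ is the cone over $L_y$. Hence $P_y$ is a complete intersection of dimension $n-2$.

The condition $\rk a\le2$ has codimension $\binom{n-1}2\ge3$. Thus $\dim Z_0\le n-3$, and every $P_y$ meets $X^\flat$. The condition $\rk a\le4$ has codimension $\binom{n-3}2$, which exceeds $n$ for $n\ge8$. This gives the last assertion.

It remains to show that the singular locus of every $P_y$ has dimension at most $n-4$. The connected complete intersection $P_y$ is then normal, hence integral.

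\medskip\noindent
\textit{Step 2: Singular points with $x_1=0$.}

For a line $\ell\subset X$, the $n$ normal derivatives of $F$ restrict to binary cubics on $\ell$. For a fixed line, lying in $X$ imposes $5$ conditions on $F$. Requiring these cubics to span a space of dimension at most $2$ imposes $2(n-2)$ more. The total exceeds the dimension $2n$ of the Grassmannian of lines. So on a general $X$ the span has dimension at least $3$ for every line.

In coordinates centered at $y$, this says that the Jacobian matrix $J$ of $(a,b,c)$ has rank at least $2$ at every $u\in L_y$. At the point $(x_0:0:u)$, the Jacobian matrix of \eqref{P} contains the columns of $J$ and the column
\[
\big(\partial_1A+3x_0,\ \ \partial_1B-3x_0^2,\ \ \partial_1C+x_0^3\big).
\]
As $x_0$ varies, this column does not stay in any plane. So $P_y$ has only finitely many singular points on each line of $X$ through $y$. Its singular points with $x_1=0$ therefore form a set of dimension at most $n-4$.

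\medskip\noindent
\textit{Step 3: Singular points with $x_1=1$.}

On this chart $x_0=-A/3$, and $P_y$ becomes
\[
\{B=A^2/3,\ \ C=A^3/27\}\subset\mathbb A^n,
\]
where $A,B,C$ are arbitrary polynomials of degrees at most $2,3,4$. Let $\Sigma$ be the set of its points where the Jacobian matrix has rank at most $1$. For fixed $A$, membership of a given point in $\Sigma$ is a condition of codimension $2+(n-1)=n+1$ on the first order jets of $B$ and $C$ at that point. The first order jets of a cubic at three non-collinear points can be prescribed independently. Indeed, in suitable homogeneous coordinates they are the coefficients of the monomials $X_i^2X_j$ with $i=0,1,2$.

The tuples $(A,B,C,p_1,p_2,p_3)$ with non-collinear $p_i\in\Sigma$ therefore form a set of dimension $\dim\mathcal A-3$. If $\Sigma$ has a component of dimension at least $n-3$ that is not a line, the fiber over $(A,B,C)$ has dimension at least $3(n-3)$. This happens in codimension at least $3n-6>n$.

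The remaining possibility is that $n=4$ and $\Sigma$ contains a line. On this line $A^2=3B$, so $A$ has degree at most $1$ there. Consider the tuples $(A,B,C,p_1,p_2)$ with distinct $p_i\in\Sigma$ and with $A$ of degree at most $1$ on $\overline{p_1p_2}$. They form a set of dimension $\dim\mathcal A-3$, and the relevant fibers have dimension at least $2$. So this case occurs in codimension at least $5>n$.

Thus, on a general quartic, $\dim\Sigma\le n-4$ for every $y$.
\end{proof}

\end{document}
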